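\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}

\title{A symplectic Torelli theorem for orbifold del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that two del Pezzo surfaces with quotient singularities are symplectomorphic if and only if they are related by equisingular deformations. There is no restriction on the Picard rank or the index, and no anticanonical divisor is required. In particular, the $\Q$-Gorenstein families which mirror symmetry aims to classify are determined by their underlying symplectic orbifolds. More generally, the symplectic structure determines the deformation class of every rational orbifold surface whose canonical class is not pseudoeffective. The proof uses no classification. It reduces an arbitrary surface to a log Calabi-Yau pair whose period point is a topological invariant.
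\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\addtocounter{section}{-1}

\section{Introduction}
\subsection{Main results}
By an \textit{orbifold surface} we mean a normal complex projective surface $X$ with quotient singularities, regarded as an orbifold with isolated singular points. It is \textit{del Pezzo} if $-K_X$ is ample. A deformation is \textit{equisingular} if it is locally analytically trivial. Diffeomorphisms and differential forms are understood in the orbifold sense.

\begin{thm}[Symplectic Torelli theorem]\label{thm:main}
Let $X,X'$ be orbifold del Pezzo surfaces, with K\"ahler forms $\omega,\omega'$ representing their first Chern classes. The following are equivalent:
\begin{enumerate}
\item $X$ and $X'$ are joined by a chain of equisingular deformations of orbifold del Pezzo surfaces.
\item $(X,\omega)$ and $(X',\omega')$ are symplectomorphic.
\item There is a diffeomorphism $f:X\to X'$ such that $\omega$ and $f^*\omega'$ are joined by a path of symplectic forms.
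\end{enumerate}
Given $f$ as in \textup{(3)}, the chain in \textup{(1)} can be chosen to induce $f^*$ on $H^2(-;\Q)$.
\end{thm}

\begin{cor}\label{cor:qG}
Two del Pezzo surfaces with cyclic quotient singularities are $\Q$-Gorenstein deformation equivalent if and only if their general $\Q$-Gorenstein deformations, equipped with anticanonical K\"ahler forms, are symplectomorphic.
\end{cor}

The del Pezzo case is the essential step in a more general statement.

\begin{thm}\label{thm:general}
Let $X,X'$ be rational orbifold surfaces with arbitrary K\"ahler forms $\omega,\omega'$, and suppose that $K_X$ is not pseudoeffective. If $(X,\omega)$ and $(X',\omega')$ are symplectomorphic, then $X$ and $X'$ are joined by a chain of equisingular deformations.
\end{thm}

This applies to all the effective log Calabi-Yau orbifolds of \cite{Sim}. The corresponding statement for surfaces of general type is false: Catanese \cite{Cat} showed that Manetti's surfaces are symplectomorphic without being deformation equivalent.

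\subsection{Mirror symmetry and the classification problem}
The programme of \cite{ACC} seeks to classify $\Q$-Gorenstein families of orbifold del Pezzo surfaces through their mirrors, which are recognized by Gromov-Witten invariants. Such an approach can succeed only if the symplectic orbifold remembers the algebraic family. Corollary \ref{cor:qG} says that it always does.

Most tools in this subject need an anticanonical divisor. This is the case for the toric degenerations of \cite{ACC}, and for Simeonov's extension \cite{Sim} to orbifolds of the mirror theorem of Hacking and Keating \cite{HK}. Many orbifold del Pezzo surfaces have no such divisor, for example the Johnson-Koll\'ar series \cite{JK}. We do not construct mirrors for these surfaces. We show instead that, for the purpose of classification, they can be reduced to the log Calabi-Yau case.

\subsection{Earlier work}
For smooth surfaces, Theorem \ref{thm:main} follows from the list of ten families, which are topologically distinct. No complete list is known for orbifolds. In Picard rank one, Lacini \cite{Lac} sorted the surfaces into series, extending the work of Keel and McKernan \cite{KM}. Palka and Pe\l ka \cite{PP1,PP2} classify up to isomorphism the rank one surfaces whose resolution has a ruling meeting the exceptional divisor at most three times, and those arising from singular anticanonical curves on Du Val surfaces.

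On the symplectic side, Li and Mak \cite{LM} proved a Torelli theorem for log Calabi-Yau divisors. Li and Ning treated connected divisors of log Kodaira dimension $-\infty$ in \cite{LN1}, and proved a Torelli theorem for the resolutions of weighted projective planes in \cite{LN2}. Both Torelli theorems are homological. The example below shows that homology does not suffice in our setting.

\subsection{The reduction to log Calabi-Yau pairs}
Let $Y$ be a smooth rational surface with $-K_Y$ big, and let $D(Y)$ be the union of the curves on which $K_Y$ is non-negative. For the minimal resolution of an orbifold del Pezzo surface, this is the exceptional divisor. A \textit{forest} is a simple normal crossing divisor with rational components whose dual graph has no cycles.

\begin{thm}[Reduction theorem]\label{thm:reduction}
Let $Y$ be a smooth projective rational surface with $-K_Y$ big and $\rho(Y)\geq3$, and put $D=D(Y)$. There is a $(-1)$-curve $E\subset Y$ with one of the following properties:
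\begin{itemize}
\item[(a)] $D+E$ is a forest and $E\cdot D\leq2$.
\item[(b)] The components of $D+E$ form a basis of $\Pic(Y)_\Q$, and $D+E$ is the disjoint union of a divisor $C\in|-K_Y|$ containing $E$ and a forest $R$ of $(-2)$-curves.
\end{itemize}
\end{thm}

A symplectic deformation gives a path of tamed almost complex structures on $Y$ for which $D$ is holomorphic, and $E$ survives along a generic such path. In case (a) we contract $E$ and use induction, since the possible centres of the inverse blowup form a connected set. In case (b) we use the Torelli theorem of Gross, Hacking and Keel \cite{GHK}. The period point of $(Y,C)$ is the holonomy of flat bundles on $Y\setminus R$ around the loop in $C$, so it is constant along the path.

The proof of Theorem \ref{thm:reduction} starts from a curve of minimal anticanonical degree. This method, Lemmas \ref{lem:minimal} and \ref{lem:cycle}, and the divisor $\Gamma$ below come from Zhang \cite{Zha} and Gurjar-Zhang \cite{GZ}. The two alternatives are close to the swaps and the descendants with elliptic boundary of \cite{PP1}. We avoid a long case analysis by using the unobstructedness of deformations (see \cite{HP}) to force a $\C^\times$-action in the hardest case. The persistence of exceptional spheres relative to a divisor is due to McDuff and Opshtein \cite{MO}.

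\subsubsection{Example}
Let $\mathbb Z/3$ permute the coordinates of $\PP^2$ cyclically. The quotient has three $A_2$ points, and the coordinate triangle descends to a nodal anticanonical curve. Resolve the singular points, blow up the node, and then blow up one of the two new nodes. The result is a surface $Y$ as in (b), with $C$ a triangle and $D(Y)$ of type $4A_2$. The triple cover is connected over $C$, so the period point has order three.

The complex conjugate surface has the same Picard lattice, canonical class, negative curves and ample cone, but the inverse period point. By Proposition \ref{prop:period}, no symplectic deformation induces this identification of lattices.

\subsection{Organization of the paper}
Section \ref{sec:reduction} is algebraic and proves Theorem \ref{thm:reduction}. Section \ref{sec:paths} studies exceptional curves and periods along paths of almost complex structures. Section \ref{sec:torelli} proves the remaining results. Two local constructions are deferred to the appendix.

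\section{Rational surfaces with big anticanonical class}\label{sec:reduction}
\subsection{Preliminaries}
Throughout this section, $Y$ is a smooth projective rational surface, $K=K_Y$, $-K$ is big and $D=D(Y)$. Bigness gives $K\cdot Q<0$ for every nonzero nef class $Q$. For a reduced divisor $Z$ we have $h^1(\OO_Z)=h^0(K+Z)$, so $Z$ is a forest exactly when $|K+Z|=\emptyset$.

Let $-K=P+\Delta$ be the Zariski decomposition, with $P$ nef and big. The curves orthogonal to $P$ form a negative definite forest, and $K$ is negative on every other curve. Thus $D$ is a negative definite forest with $P\cdot D=0$, its components satisfy $D_j^2=-b_j\leq-2$, and all other negative curves are $(-1)$-curves.

By \cite{TVV}, the Cox ring of $Y$ is finitely generated. Hence, when $\rho(Y)\geq3$, the cone of curves is generated by finitely many negative curves. Finally,
\begin{equation}\label{eq:unobstructed}
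H^2(Y,T_Y(-\log D))=0.
\end{equation}
Indeed, the dual space is $\mathrm{Hom}(\OO(-K),\Omega^1_Y(\log D))$, and $\Omega^1_Y(\log D)$ contains no big line bundle by the Bogomolov-Sommese theorem \cite[Corollary 6.9]{EV}.

\begin{lemma}\label{lem:Gamma}
Let $E$ be a $(-1)$-curve such that $D+E$ is a forest and $E$ meets three components $D_1,D_2,D_3$ of $D$. Then the class
$$\Gamma=K+2E+D_1+D_2+D_3$$
is effective, orthogonal to $E,D_1,D_2,D_3$, and non-negative on every component of $D$. Moreover, $\Gamma^2=K\cdot\Gamma$.
\end{lemma}
\begin{proof}
The three components are disjoint, and the intersection numbers follow by adjunction. In particular $\Gamma\cdot(\Gamma-K)=0$, so $\chi(\Gamma)=1$. Also $h^2(\Gamma)=h^0(K-\Gamma)=0$.
\end{proof}

For the rest of this section, assume that $\rho=\rho(Y)\geq3$.

\begin{lemma}
If $D$ has at most $\rho-2$ components, then \textup{(a)} holds.
\end{lemma}
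\begin{proof}
The space $D^\perp\subset\Pic(Y)_{\mathbb R}$ orthogonal to all components of $D$ has dimension at least two. Its nef classes are cut out by finitely many inequalities $Q\cdot E\geq0$, with $E$ a $(-1)$-curve. They include $P$ but not $-P$. Hence some nonzero nef $Q\in D^\perp$ is orthogonal to a $(-1)$-curve $E$. Since $K\cdot Q<0$, no class $K+Z$ with $Z$ supported on $D+E$ is effective. So $D+E$ is a forest, and $E\cdot D\leq2$ by Lemma \ref{lem:Gamma}.
\end{proof}

\subsection{Curves of minimal degree}
We may now assume that $D$ has $\rho-1$ components. Then $D^\perp$ is spanned by $P$, and $\Delta=\sum a_jD_j$ with $a_j\geq0$. The equation $(K+\Delta)\cdot D_j=0$ gives
\begin{equation}\label{eq:coeff}
a_j\geq1-2/b_j.
\end{equation}
Put $\deg Z=P\cdot Z$, so that $\deg K=-P^2<0$. Curves outside $D$ have positive degrees with bounded denominators. Let $\delta$ be the least of these degrees, and call the curves of degree $\delta$ \textit{minimal}.

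\begin{lemma}\label{lem:minimal}
There is a minimal $(-1)$-curve.
\end{lemma}
\begin{proof}
Among the minimal curves, choose $B$ with the smallest intersection with a fixed ample divisor. Then every member of $|B|$ is reduced and irreducible. Suppose that $B^2\geq0$. Since $K\cdot B<0$, Riemann-Roch gives $\dim|B|\geq1$.

If $p_a(B)>0$, then $K+B\sim Z\geq0$. As $\deg Z<\delta$, the divisor $Z$ is supported on $D$. Then $Z^2=Z\cdot(K+B)\geq0$, so $Z=0$. It follows that $B\cdot D=0$, and a member of $|B|$ through a point of $D$ is reducible.

If $p_a(B)=0$, blow up $B^2$ general points of $B$. Its strict transform is a fibre of a ruling for which the exceptional curves are sections. This ruling has a reducible fibre, which gives a reducible member of $|B|$. Both cases are impossible, so $B^2<0$.
\end{proof}

\begin{lemma}\label{lem:cycle}
If $E$ is a minimal $(-1)$-curve and $D+E$ is not a forest, then \textup{(b)} holds.
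\end{lemma}
\begin{proof}
Choose $C\leq D+E$ smallest with $K+C\sim Z\geq0$. Then $C$ contains $E$ and shares no component with $Z$. Again $\deg Z<\delta$, so $Z$ is supported on $D$, and $Z^2=Z\cdot(K+C)\geq0$ forces $Z=0$. A component $D_j\not\subset C$ satisfies $0\leq C\cdot D_j=-K\cdot D_j\leq0$, so it is a $(-2)$-curve disjoint from $C$. The components of $D+E$ form a basis because $\deg E>0$.
\end{proof}

It remains to prove Theorem \ref{thm:reduction} under the following assumption:
\begin{equation}\label{eq:assumption}
\text{for every minimal $(-1)$-curve $L$, $D+L$ is a forest and $L\cdot D\geq3$.}
\end{equation}
Fix a minimal $(-1)$-curve $E$ and three components $D_1,D_2,D_3$ meeting it, with $b_1\leq b_2\leq b_3$. Since $0<\deg E=1-\Delta\cdot E$, we have
\begin{equation}\label{eq:sum}
a_1+a_2+a_3<1.
\end{equation}
By \eqref{eq:coeff}, $\sum 1/b_i>1$. So $(b_1,b_2,b_3)$ is either $(2,2,b)$, or $(2,3,b)$ with $3\leq b\leq5$.

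The effective class $\Gamma$ of Lemma \ref{lem:Gamma} has degree less than $2\delta$. If it has a representative supported on $D$, then $\Gamma^2\geq0$ and so $\Gamma=0$. Therefore
\begin{equation}\label{eq:dichotomy}
\Gamma=0\qquad\text{or}\qquad\Gamma=L+Z,
\end{equation}
where $L\not\subset D$ is an irreducible curve and $Z\geq0$ is supported on $D$. Here $L\neq E$, because $|K+D+E|=\emptyset$.

\subsection{The case $(2,2,b)$}
We show that this case contradicts \eqref{eq:assumption}. The divisor $F=D_1+2E+D_2$ is a fibre of a ruling, with $\deg F=2\delta$ and $\Gamma=K+F+D_3$.

Since $K\cdot F=-2$, the $(-1)$-curves in any singular fibre have total multiplicity at least two. Comparing degrees, the total is exactly two. It follows that these curves are minimal and that all other components of the fibre are $(-2)$-curves. If a vertical $(-1)$-curve $L$ meets two vertical $(-2)$-curves $A,A'$, then $A+2L+A'$ is the whole fibre.

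Suppose first that $\Gamma=0$. Then $D_3$ is the only horizontal component of $D$, and every vertical $(-1)$-curve meets it once. By \eqref{eq:assumption}, every singular fibre has the form $A+2L+A'$. The double cover $D_3\to\PP^1$ is ramified at each of them, so there are at most two, and $\rho\leq6$. But $K^2=(F+D_3)^2=4-b\leq2$, which gives $\rho\geq8$.

Suppose next that $\Gamma=L+Z$. As $\Gamma\cdot F=0$ and $\deg L<2\delta$, the curve $L$ is a vertical $(-1)$-curve and $Z$ consists of vertical $(-2)$-curves. Hence
$$-1=K\cdot\Gamma=\Gamma^2=(-1+D_3\cdot L)+\Gamma\cdot Z.$$
So $D_3\cdot L=\Gamma\cdot Z=0$. Then $\Gamma\cdot L=-1$ gives $Z\cdot L=0$, whence $Z^2=0$ and $\Gamma=L$.

Since $L\cdot D\geq3$, there is a horizontal component $H\neq D_3$ of $D$. Every such component satisfies
$$L\cdot H=(K+F+D_3)\cdot H\geq F\cdot H.$$
So $L$ has multiplicity one in its fibre, and $H$ meets no other component of that fibre. The fibre therefore contains a second $(-1)$-curve $L'$, also of multiplicity one. The curve $L'$ meets at most one vertical component of $D$, and no horizontal one except possibly $D_3$. This contradicts \eqref{eq:assumption}.

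\subsection{The case $(2,3,b)$}
\subsubsection{Contraction to a cuspidal curve}
The divisor $N=6E+3D_1+2D_2+D_3$ is orthogonal to $E,D_1,D_2$, and $N\cdot D_3=6-b>0$. So $N$ is nef and big, and $N\cdot\Gamma=0$. In the second case of \eqref{eq:dichotomy}, $L$ is therefore a $(-1)$-curve disjoint from the support of $N$. Then $\Gamma\cdot L=-1$, so $Z\cdot L=0$ and $Z^2=\Gamma\cdot Z\geq0$. Thus $Z=0$.

Put $\epsilon=0$ if $\Gamma=0$, and $\epsilon=1$ if $\Gamma$ is a $(-1)$-curve. Contract $\Gamma$ if it is nonzero, and then $E,D_1,D_2$. We obtain a smooth surface $V$ on which the image $\overline D_3$ is a cuspidal anticanonical curve. Its square is $6-b$, so $K^2=3-b-\epsilon$.

\subsubsection{A torus action}
\begin{lemma}
The group $\Aut^0(Y)$ is isomorphic to $\C^\times$, and fixes $E$ pointwise.
\end{lemma}
\begin{proof}
Put $\kappa=\sum_{j>3}(b_j-2)\geq0$, so that $K\cdot D=b-1+\kappa$. The divisor $D$ has $9-K^2$ components, and hence
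$$\chi(T_Y(-\log D))=2K^2-10+\sum_j(b_j-1)=K^2+K\cdot D-1=1-\epsilon+\kappa.$$
If $\epsilon=1$ and $\kappa=0$, then \eqref{eq:sum} gives
$$P^2=K^2+K\cdot\Delta=a_2-(b-2)(1-a_3)\leq a_2+a_3-1<0,$$
which is impossible. So the Euler characteristic is positive, and by \eqref{eq:unobstructed} the surface $Y$ has a nonzero vector field.

The group $\Aut^0(Y)$ preserves all negative curves, so it acts on $V$. A vector field on $V$ vanishing along $\overline D_3$ is a section of $T_V\otimes K_V\simeq\Omega^1_V$, and is therefore zero. Thus $\Aut^0(Y)$ acts on $D_3\simeq\PP^1$ with finite kernel.

Since $\rho(V)\geq7$, there is a $(-1)$-curve on $V$. It is invariant and meets $\overline D_3$ at a single smooth point. This point and the cusp give two fixed points on $D_3$, so $\Aut^0(Y)\simeq\C^\times$. Finally, the action fixes three points of $E$.
\end{proof}

\subsubsection{The end of the proof of Theorem \ref{thm:reduction}}
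We recall the structure of a smooth projective $\C^\times$-surface \cite{OW}, taking $E$ to be the source. The other fixed components are the sink, which is a curve or a point, and finitely many saddle points. From each point of $E$ a unique chain of orbit closures runs through saddle points to the sink. Every invariant curve which is not fixed pointwise lies in exactly one chain. The chains are the supports of the members of a pencil $\Phi$, which has a base point precisely when the sink is isolated. At every fixed point other than an isolated sink, exactly two invariant curves meet, and they do so transversely.

If the sink is a curve, then it lies in $D$. Otherwise $\Phi$ would be a nonzero class of square zero in $D^\perp$. Hence every $(-1)$-curve other than $E$ lies in a chain. We choose one such curve $L$ as follows.
\begin{itemize}
\item If the sink is an isolated point of $D$, take a chain whose last component lies in $D$. The chain supports a nef divisor, so it has a component $L\not\subset D$. This curve avoids the sink. Thus $\Phi\cdot L=0<\Phi^2$, so $L^2<0$ and $L$ is a $(-1)$-curve.
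\item Otherwise, take $L=\Gamma$ if $\epsilon=1$, and take a $(-1)$-curve of $V$ if $\epsilon=0$.
\end{itemize}
In either case $L$ can meet $D$ only at its two fixed points, and not at an isolated sink. So the intersections are transverse and $L\cdot D\leq2$.

Since $E\not\subset D$, a connected component of $D$ through the initial point of $L$ lies in the part of the chain preceding $L$. It cannot also contain the final point of $L$. Hence $D+L$ is a forest, and $L$ satisfies (a). \qed

\subsection{Making the anticanonical curve nodal}
In case (b), the curve $C$ is connected and each of its components has total intersection two with the others. So $C$ is a nodal cycle, two simply tangent curves, or three concurrent curves. In each case $C-E$ is a chain.

\begin{lemma}\label{lem:nodal}
In case \textup{(b)}, there are arbitrarily small deformations of $(Y,D)$ on which $C$ is a nodal cycle. They still have $-K$ big and $D=D(Y)$.
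\end{lemma}
\begin{proof}
All curves orthogonal to $P$ lie in $D$. So $-K$ is the sum of an ample class and an effective divisor supported on $D$. This is an open condition, and it implies the second claim.

Suppose that $C$ is not nodal at $p$. Consider the exact sequence
$$0\to\Theta\to T_Y(-\log D)\to\mathcal N\to0,$$
where $\mathcal N$ is the image of $T_Y(-\log D)$ in the normal bundle $\OO_E(-1)$. A vector field tangent to $D$ is tangent to $E$ at $p$, or vanishes there. So $\deg\mathcal N\leq-2$ and $H^1(\mathcal N)\neq0$.

The subsheaf $T_Y(-\log R)(-C)\subset\Theta$ has a quotient supported on a curve. Its $H^2$ is dual to $H^0(\Omega^1_Y(\log R))$, which vanishes because the components of $R$ are linearly independent. Hence $H^2(\Theta)=0$, and some class in $H^1(T_Y(-\log D))$ does not come from $H^1(\Theta)$.

By \eqref{eq:unobstructed}, this class is tangent to a deformation over a disc, and $E$ deforms with it. If the tangency or triple point persisted, the family of divisors $D+E$ would be locally trivial, and the class would come from $H^1(\Theta)$. So $C$ is nodal on nearby fibres.
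\end{proof}

\section{Paths of almost complex structures}\label{sec:paths}
\subsection{Tame paths}
A \textit{pair} $(Y,G)$ consists of a smooth projective rational surface and a simple normal crossing divisor with rational components.

\begin{defn}
A \textit{tame path} from $(Y,G)$ to $(Y',G')$ consists of:
\begin{itemize}
\item A smooth family $J_t$, $t\in[0,1]$, of almost complex structures on $Y$, starting at the given one. Each $J_t$ is tamed by some symplectic form and makes every component of $G$ holomorphic.
\item A biholomorphism $(Y,J_1)\simeq Y'$ which takes $G$ to $G'$.
\end{itemize}
We use the path to identify $\Pic(Y)=H^2(Y;\mathbb Z)$ with $\Pic(Y')$.
\end{defn}

Taming is an open and convex condition, so the taming forms can be chosen smoothly in $t$. The following two constructions are carried out in the appendix.

\begin{prop}\label{prop:local}
\leavevmode
\begin{enumerate}
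\item Let $f:X\to X'$ be a diffeomorphism of rational orbifold surfaces with K\"ahler forms, such that $\omega$ and $f^*\omega'$ are joined by symplectic forms. Then their minimal resolutions, with their exceptional divisors, are joined by a tame path which induces $f^*$ on $H^2(X;\Q)$.
\item Given a tame path starting at $(Y,G)$, suppose that $G$ is a forest and that $E\subset G$ is a $(-1)$-curve meeting at most two other components. Then the pairs obtained by contracting $E$ at both ends are joined by a tame path, compatibly with the identifications of Picard groups.
\end{enumerate}
\end{prop}

\subsection{Exceptional spheres}
A simple $J_t$-holomorphic sphere not contained in $G$ has injective points outside $G$. By standard transversality \cite[Chapter 3]{MS}, we can perturb the path away from $G$ and from $t=0,1$ so that such spheres in a class $A$, for $0<t<1$, form a manifold of dimension $2c_1(A)-1$. They then all satisfy $c_1(A)\geq1$. We always make this perturbation.

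\begin{prop}[compare {\cite[Theorem 1.2.7]{MO}}]\label{prop:transport}
Consider a tame path from $(Y,G)$ to $(Y',G')$, and let $E\not\subset G$ be a $(-1)$-curve on $Y$. Suppose that there is a nef class $Q$ on $Y'$, possibly zero, such that $Q\cdot E=0$ and $K_{Y'}$ is negative on every curve outside $G'$ orthogonal to $Q$. Then the class of $E$ is represented by a smooth family of embedded $J_t$-holomorphic spheres $E_t\not\subset G$.

If $G$ and several such curves together form a forest, then the enlarged pairs are joined by a tame path.
\end{prop}
\begin{proof}
Exceptional classes have Gromov-Witten invariant one, and two distinct exceptional classes intersect non-negatively \cite{McD,MS}. So for each $t$ we can write $[E]=\sum m_i[A_i]$, with $m_i>0$ and $A_i$ distinct simple $J_t$-holomorphic spheres.

Since $E^2=-1$, some $A_i$ has $E\cdot A_i<0$. Then $A_i^2<0$ and $A_i\not\subset G$. For $0<t<1$ we have $c_1(A_i)\geq1$ by genericity. For $t=1$ the same holds by hypothesis, since $Q\cdot A_i=0$. By adjunction, $A_i$ is an embedded exceptional sphere, and so $[A_i]=[E]$. This sphere is unique and automatically regular, so it varies smoothly.

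In a forest, two components have intersection at most one, and no three meet pairwise. By positivity of intersections, the enlarged configuration therefore has normal crossings for all $t$. An isotopy makes it constant.
\end{proof}

When both surfaces have big anticanonical class, $G=D(Y)$ and $G'=D(Y')$, the proposition applies in both directions with $Q=0$. A tame path then matches all negative curves. If $\rho\geq3$, it consequently identifies the ample cones.

\subsection{Periods}
Let $C\in|-K_Y|$ be a nodal cycle, and let $C^\perp\subset\Pic(Y)$ be the lattice orthogonal to its components. A generator of $H_1(C;\mathbb Z)$ identifies $\Pic^0(C)$ with $\C^\times$. The \textit{period point} is the restriction homomorphism $C^\perp\to\C^\times$.

\begin{prop}\label{prop:period}
Let $Y,Y'$ have big anticanonical class, and let $(Y,D(Y))$ and $(Y',D(Y'))$ be joined by a tame path. Suppose that $Y$ satisfies \textup{(b)}, and that $C$ and the corresponding divisor $C'$ are nodal cycles. Then the two period points agree, for orientations compatible with the matching of components.
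\end{prop}
\begin{proof}
Let $E_t$ be as in Proposition \ref{prop:transport}. Put $U=Y\setminus R$ and $B=C-E$. By positivity of intersections, $E_t$ lies in $U$ and meets $B$ in two points counted with multiplicity. We can label these points $p_t,q_t$ continuously in $t$.

Let $\ell_t$ be a loop which runs from $p_t$ to $q_t$ in $E_t$ and returns in $B$. Both $E_t$ and $B$ are simply connected, so $[\ell_t]\in H_1(U;\mathbb Z)$ is well defined and independent of $t$. Orient $C$ and $C'$ by $\ell_0$ and $\ell_1$.

Let $\mathcal L\in C^\perp$. By the basis property in (b), a positive power of $\mathcal L$ has the form $\OO(\sum r_jR_j)$. Hence $\mathcal L|_U$ is flat, with holonomy $\lambda\in H^1(U;\C^\times)$, and its period is $\lambda(\ell_0)$.

The components of $R$ are independent, so $H^1(U;\C)=0$. Thus $H^1(U;\C^\times)\to H^2(U;\mathbb Z)$ is injective, and $\lambda$ is determined by $c_1(\mathcal L)$. The same construction for $J_1$ therefore gives the same $\lambda$, and the period on $Y'$ is $\lambda(\ell_1)=\lambda(\ell_0)$.
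\end{proof}

\section{The proof of the Torelli theorems}\label{sec:torelli}
\subsection{Families of marked pairs}
A marking of a pair is an identification of its Picard group with a fixed lattice. Call two marked pairs \textit{related} if they lie on a common irreducible component of the moduli stack of marked pairs. By \eqref{eq:unobstructed}, this stack is smooth at $(Y,D(Y))$ whenever $-K_Y$ is big. Such a pair lies on only one component.

\begin{lemma}\label{lem:related}
\leavevmode
\begin{enumerate}
\item Two pairs with matching components are related if and only if they are related after deleting a matching $(-1)$-curve from their divisors.
\item In the situation of Proposition \ref{prop:local}(2), if the contracted pairs are related, then so are the original pairs.
\end{enumerate}
\end{lemma}
\begin{proof}
A $(-1)$-curve deforms uniquely in any family, and having normal crossings is an open condition. This proves (1).

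For (2), the centre of the inverse blowup is either a point off the divisor, a smooth point of the divisor on a prescribed component, or the unique intersection point of two prescribed components. In each case the choices form a smooth family with connected fibres over the given irreducible component. Its total space is irreducible, and blowing up gives a family containing both original pairs.
\end{proof}

We use the following form of the Torelli theorem for log Calabi-Yau pairs.

\begin{thm}[{\cite[Theorem 1.8]{GHK}}]\label{thm:GHK}
Let $(Y,C)$ and $(Y',C')$ be smooth rational surfaces with oriented nodal anticanonical cycles. An isometry of Picard groups is induced by an isomorphism of pairs if it matches the components of the cycles in their cyclic order, the ample cones and the period points.
\end{thm}

\begin{thm}\label{thm:big}
Let $Y,Y'$ be smooth rational surfaces with big anticanonical class. If $(Y,D(Y))$ and $(Y',D(Y'))$ are joined by a tame path, then they are related, for the markings identified by the path.
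\end{thm}
\begin{proof}
We use induction on $\rho(Y)$. If $\rho(Y)\leq2$, the surfaces are $\PP^2$ or Hirzebruch surfaces. The identification of Picard groups preserves the canonical class and the negative curves, so it is induced by an isomorphism. Otherwise, let $E$ be given by Theorem \ref{thm:reduction}.

In case (a), Proposition \ref{prop:transport} extends the path to $D(Y)+E$, and Proposition \ref{prop:local}(2) contracts $E$. We obtain a tame path from $(\overline Y,\overline D)$ to $(\overline Y',\overline D')$, and both surfaces have big anticanonical class. The divisor $\overline D$ consists of $D(\overline Y)$ and at most two $(-1)$-curves, and likewise for $\overline D'$. The induction hypothesis and Lemma \ref{lem:related} complete this case.

In case (b), the surface $Y'$ also satisfies (b), by Proposition \ref{prop:transport}. Use Lemma \ref{lem:nodal} to deform both pairs so that their anticanonical curves are nodal. This does not change their components in the moduli stack, and the tame path extends along these deformations. The path identifies the ample cones and, by Proposition \ref{prop:period}, the period points. By Theorem \ref{thm:GHK}, the deformed marked pairs are isomorphic.
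\end{proof}

\subsection{Orbifold del Pezzo surfaces}
Quotient singularities are rational and taut. So a family of minimal resolutions, together with their exceptional divisors, contracts to an equisingular family of orbifold surfaces \cite{Bri,Wah}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Along a path in an equisingular family of del Pezzo surfaces, the underlying orbifold is constant and we can choose anticanonical K\"ahler forms smoothly. Moser's argument shows that (1) implies (2). Clearly (2) implies (3).

Assume (3). By Proposition \ref{prop:local}(1) and Theorem \ref{thm:big}, the marked minimal resolutions lie on one irreducible component of the moduli stack. The locus where the contracted surface is del Pezzo is open in this component, and hence connected. This proves (1). The markings give the statement about cohomology.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:qG}]
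The $\Q$-Gorenstein deformation space of a del Pezzo surface with cyclic quotient singularities is smooth, and its general member has $\Q$-Gorenstein rigid singularities \cite[Lemma 6]{ACC}. So in each deformation class, the surfaces with rigid singularities form a connected dense open locus, on which all deformations are equisingular. Conversely, equisingular deformations are $\Q$-Gorenstein. Now apply Theorem \ref{thm:main}.
\end{proof}

\subsection{The general case}
\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $(Y,D)$ and $(Y',D')$ be the minimal resolutions with their exceptional divisors. By Proposition \ref{prop:local}(1), they are joined by a tame path which identifies a real ample class $\alpha$ on $X$ with one on $X'$. We show by induction on $\rho(Y)$ that this implies they are related.

The path also identifies $K_X$ with $K_{X'}$. Let $s>0$ be the largest number for which $Q=\alpha+sK_X$ is nef on both surfaces. It is finite because $K_X$ is not nef. By the cone and contraction theorems, $Q$ is semiample on both.

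On either resolution, the canonical class is negative on every non-exceptional curve orthogonal to $Q$. Hence Proposition \ref{prop:transport} matches the negative curves orthogonal to $Q$ on the two sides. Let $G\supset D$ and $G'\supset D'$ be their unions. There are three cases.

If $Q=0$, both surfaces are del Pezzo, and Theorem \ref{thm:big} applies.

If $Q\neq0$ and $Q^2=0$, then $Q$ defines rulings whose singular fibres make up $G$ and $G'$. Contract matching $(-1)$-curves in these fibres until we reach two Hirzebruch surfaces with the same marked lattice and the same number of distinguished fibres. These pairs are related. Each contracted curve meets at most two other components, so the blowup argument of Lemma \ref{lem:related} applies.

If $Q^2>0$, then $Q$ defines birational contractions $X\to\overline X$ and $X'\to\overline X'$ onto orbifold surfaces, and descends to an ample class on both. By the choice of $s$, we have $G\neq D$. The exceptional locus of any resolution of a quotient singularity is a forest. So the minimal resolutions of $\overline X$ and $\overline X'$ are reached from $(Y,G)$ and $(Y',G')$ by matching contractions as in Proposition \ref{prop:local}(2). They are therefore joined by a tame path. Since $K_{\overline X}$ is not pseudoeffective, the induction hypothesis and Lemma \ref{lem:related} finish the proof.
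\end{proof}

\appendix
\section{Resolving and contracting along a tame path}
We prove Proposition \ref{prop:local}, by methods going back to \cite{MP}. Write $S$ for an orbifold point in case (1), and for the sphere $E$ in case (2). In case (1), begin by choosing almost complex structures $J_t$ on $X$, tamed by the given forms and joining the two complex structures.

\subsection{Local models}
We construct a smooth family of integrable structures $I_t$ near $S$. It agrees with $J_t$ at the points of $S$ for all $t$, and on a neighbourhood of $S$ for $t=0,1$.

In case (1), the tangent spaces $(T_SX,J_t)$ are isomorphic representations of the local group, and we identify them smoothly in $t$. At $t=0,1$, choose equivariant holomorphic charts with these derivatives. Interpolating their higher order terms linearly gives charts for all $t$, and these define $I_t$.

In case (2), we define $I_t$ by tubular neighbourhoods modelled on $\OO_{\PP^1}(-1)$. We require them to be $J_t$-linear along $E$ and to identify the other branches of $G$ with the fibres over $0$ and $\infty$, as needed. At $t=0,1$ they can be chosen holomorphic, by straightening the branches on the blowdown.

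The first order data consist of a holomorphic parametrization of $E$, a complex splitting of its normal sequence, and a smooth complex isomorphism of its normal bundle with $\OO(-1)$. Subject to the conditions at the marked points, these form a connected space. So the choices at the two ends extend to a family, by the isotopy theorem for tubular neighbourhoods.

In both cases, the tensor $W_t=(J_t+I_t)^{-1}(J_t-I_t)$ anticommutes with $I_t$ and vanishes along $S$, and
$$J_t=I_t(1+W_t)(1-W_t)^{-1}.$$
Multiply $W_t$ by a cutoff function which vanishes near $S$ and equals one outside a small neighbourhood. This makes $J_t=I_t$ near $S$. The change is $C^0$-small, so tameness is preserved. It fixes the endpoints, and it keeps $G$ holomorphic because $W_t$ preserves its tangent planes. We can now resolve or contract $S$ in the local models. It remains to check tameness for each $t$.

\subsection{Taming forms}
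Let $\omega$ tame $J_t$. Choose a K\"ahler form $\eta$ near $S$ with the same restriction to $S$ as $\omega$. Then $\eta-\omega=d\beta$ with $|\beta|=O(r)$, where $r$ is the distance to $S$. Take a cutoff function $\chi$ equal to one near $S$, with $|d\chi|\leq\varepsilon/r$. For small $\varepsilon$, the closed form
$$\omega+d(\chi\beta)=(1-\chi)\omega+\chi\eta+d\chi\wedge\beta$$
tames $J_t$ and is K\"ahler near $S$.

In case (1), pull this form back to the resolution. Add a small multiple of a curvature form, supported near the exceptional locus, of a relatively ample exceptional divisor. This is the usual construction of a K\"ahler form on a resolution.

In case (2), the form equals $i\partial\bar\partial\varphi$ on a punctured ball in the blowdown, where $\varphi$ is strictly plurisubharmonic and tends to $-\infty$ at the origin. Replace $\varphi$ by a regularized maximum of $\varphi$ and $|z|^2-c$, with $c\gg0$. In each case the resulting form tames the new almost complex structure. \qed

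\begin{thebibliography}{GHK}
\bibitem[ACC]{ACC} M.~Akhtar, T.~Coates, A.~Corti, L.~Heuberger, A.~Kasprzyk, A.~Oneto, A.~Petracci, T.~Prince and K.~Tveiten, \textit{Mirror symmetry and the classification of orbifold del Pezzo surfaces}, Proc. Amer. Math. Soc. 144 (2016).
\bibitem[Bri]{Bri} E.~Brieskorn, \textit{Rationale Singularit\"aten komplexer Fl\"achen}, Invent. Math. 4 (1968).
\bibitem[Cat]{Cat} F.~Catanese, \textit{Symplectic structures of algebraic surfaces and deformation}, arXiv:math/0207254.
\bibitem[EV]{EV} H.~Esnault and E.~Viehweg, \textit{Lectures on vanishing theorems}, Birkh\"auser, 1992.
\bibitem[GHK]{GHK} M.~Gross, P.~Hacking and S.~Keel, \textit{Moduli of surfaces with an anti-canonical cycle}, Compos. Math. 151 (2015).
\bibitem[GZ]{GZ} R.~V.~Gurjar and D.-Q.~Zhang, \textit{$\pi_1$ of smooth points of a log del Pezzo surface is finite. I}, J. Math. Sci. Univ. Tokyo 1 (1994).
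\bibitem[HK]{HK} P.~Hacking and A.~Keating, \textit{Homological mirror symmetry for log Calabi-Yau surfaces}, Geom. Topol. 26 (2022).
\bibitem[HP]{HP} P.~Hacking and Yu.~Prokhorov, \textit{Smoothable del Pezzo surfaces with quotient singularities}, Compos. Math. 146 (2010).
\bibitem[JK]{JK} J.~M.~Johnson and J.~Koll\'ar, \textit{K\"ahler-Einstein metrics on log del Pezzo surfaces in weighted projective 3-spaces}, Ann. Inst. Fourier 51 (2001).
\bibitem[KM]{KM} S.~Keel and J.~McKernan, \textit{Rational curves on quasi-projective surfaces}, Mem. Amer. Math. Soc. 140 (1999).
\bibitem[Lac]{Lac} J.~Lacini, \textit{On rank one log del Pezzo surfaces in characteristic different from two and three}, arXiv:2005.14544.
\bibitem[LM]{LM} T.-J.~Li and C.~Y.~Mak, \textit{Symplectic log Calabi-Yau surface---deformation class}, arXiv:1510.06131.
\bibitem[LN1]{LN1} T.-J.~Li and S.~Ning, \textit{Symplectic log Kodaira dimension $-\infty$, affine-ruledness and unicuspidal rational curves}, arXiv:2501.14668.
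\bibitem[LN2]{LN2} T.-J.~Li and S.~Ning, \textit{Symplectic log Kodaira dimension $-\infty$, Hirzebruch-Jung strings and weighted projective planes}, arXiv:2605.09788.
\bibitem[McD]{McD} D.~McDuff, \textit{The structure of rational and ruled symplectic 4-manifolds}, J. Amer. Math. Soc. 3 (1990).
\bibitem[MO]{MO} D.~McDuff and E.~Opshtein, \textit{Nongeneric $J$-holomorphic curves and singular inflation}, Algebr. Geom. Topol. 15 (2015).
\bibitem[MP]{MP} D.~McDuff and L.~Polterovich, \textit{Symplectic packings and algebraic geometry}, Invent. Math. 115 (1994).
\bibitem[MS]{MS} D.~McDuff and D.~Salamon, \textit{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.
\bibitem[OW]{OW} P.~Orlik and P.~Wagreich, \textit{Algebraic surfaces with $k^*$-action}, Acta Math. 138 (1977).
\bibitem[PP1]{PP1} K.~Palka and T.~Pe\l ka, \textit{Classification of del Pezzo surfaces of rank one. I. Height 1 and 2. II. Descendants with elliptic boundaries}, arXiv:2412.21174.
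\bibitem[PP2]{PP2} K.~Palka and T.~Pe\l ka, \textit{Classification of del Pezzo surfaces of rank one. III. Height 3}, arXiv:2508.13609.
\bibitem[Sim]{Sim} B.~Simeonov, \textit{Homological mirror symmetry for orbifold log Calabi-Yau surfaces}, arXiv preprint, February 2026.
\bibitem[TVV]{TVV} D.~Testa, A.~V\'arilly-Alvarado and M.~Velasco, \textit{Big rational surfaces}, Math. Ann. 351 (2011).
\bibitem[Wah]{Wah} J.~Wahl, \textit{Equisingular deformations of normal surface singularities. I}, Ann. of Math. 104 (1976).
\bibitem[Zha]{Zha} D.-Q.~Zhang, \textit{Logarithmic del Pezzo surfaces of rank one with contractible boundaries}, Osaka J. Math. 25 (1988).
\end{thebibliography}
\end{document}
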